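# Hyperbolicity of renormalization from a priori bounds

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that quadratic-like renormalization is uniformly hyperbolic on every invariant set with a priori bounds. Neither bounded periods nor real symmetry are assumed, and the constants depend only on the modulus bound. This yields hyperbolic horseshoes with infinitely many complex symbols, for instance for all maximal Mandelbrot copies lying a definite distance from the main molecule. We also show that bounds along a single orbit imply local connectivity of the Mandelbrot set at the corresponding parameter. The main tool is an estimate, uniform in the period, for almost invariant quadratic differentials.

## Contents

1. Introduction
2. Geometry of bounded orbits
3. Contraction along hybrid classes
4. Almost invariant quadratic differentials
5. Transverse disks
6. Hyperbolicity, rigidity and the horseshoe

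# 1. Introduction

1.1. *The problem.* Lyubich [L1] proved that a renormalization operator of real bounded type is hyperbolic on its horseshoe. The theorem was later extended to all real combinatorics [L3], and to all bounded complex combinatorics [DL]. Meanwhile, a priori bounds have been found for large classes of combinatorics that are neither real nor bounded [KL], [KKL]. We show that a priori bounds are the only input that hyperbolicity requires.

1.2. *Statement of the results.* We use the terminology of [L1]. Let $\mathcal M$ be the Mandelbrot set, $\chi$ the straightening, and $\mathcal C(\mu)$ the set of quadratic-like germs with connected Julia set and modulus at least $\mu$.

A family $\mathcal L$ of pairwise disjoint little Mandelbrot copies, finite or infinite, is called *admissible* if each of its members is primitive or maximal. The main example is the family of all maximal copies, whose operator generates every other renormalization. Let $R=R_{\mathcal L}$. A germ $f$ is *$\mu$-bounded* if $R^nf$ is defined and belongs to $\mathcal C(\mu)$ for all $n\ge0$. Let $\mathcal A_\mu$ be the set of two-sided $R$-orbits $\mathbf f=(f_n)_{n\in\mathbb Z}$ in $\mathcal C(\mu)$.

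The tangent space at $f$ contains the horizontal hyperplane $E^h(f)$, tangent to the hybrid class. We write $\|v\|$ for the sup-norm of a tangent vector on a definite neighborhood of $K(f)$, and $|v|_\perp$ for the norm of its component transverse to $E^h(f)$ (see §2.1).

HYPERBOLICITY THEOREM. *For every $\mu>0$ there are $C$, $n_0$ and $\lambda>1$ such that the following holds for every admissible family.*

(i) *If $f$ is $\mu$-bounded, then*
$$\|DR^nv\|\le C\lambda^{-n}\|v\|\qquad(v\in E^h(f),\ n\ge n_0),$$
$$|DR^nv|_\perp\ge C^{-1}\lambda^{n}|v|_\perp\qquad(\text{all } v,\ n\ge0).$$

(ii) *If moreover $\tilde f\in\mathcal C(\mu)$ is hybrid equivalent to $f$, then $\operatorname{dist}(R^nf,R^n\tilde f)\le C\lambda^{-n}$.*

(iii) *There is a $DR$-invariant family of complex lines $E^u(\mathbf f)$, $\mathbf f\in\mathcal A_\mu$, on which $\|u\|\le C|u|_\perp$.*

*Thus $R$ is uniformly hyperbolic on $\mathcal A_\mu$, with one-dimensional unstable direction.*

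Call $\mathcal L$ *shrinking* if for each $\varepsilon>0$ only finitely many of its members have diameter greater than $\varepsilon$. Any family of maximal copies is shrinking (Lemma 6.1).

RIGIDITY THEOREM. *Let $\mathcal L$ be admissible and shrinking. If $P_c:z\mapsto z^2+c$ is $\mu$-bounded for some $\mu>0$, then the nest of little copies containing $c$ shrinks to $c$. Hence $\mathcal M$ is locally connected at $c$.*

We say that $\mathcal L$ *has a priori bounds* if, for some $\mu>0$, every sequence in $\mathcal L^{\mathbb N}$ is the combinatorics of a $\mu$-bounded germ.

HORSESHOE THEOREM. *Let $\mathcal L$ be admissible and shrinking. Then an orbit in $\mathcal A_\mu$ is determined by its itinerary. If $\mathcal L$ has a priori bounds $\mu$, there is a continuous bijection $\mathcal L^{\mathbb Z}\to\mathcal A_\mu$ conjugating the shift to $R$.*

Consequently there is a uniformly hyperbolic horseshoe for each of the following infinite families of complex combinatorics:

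- the maximal copies at distance at least $\eta>0$ from the main molecule (the bounds are in [K], [KL]; see also [AL, §5]);
- any parabolically bounded family of maximal primitive copies (the bounds are [KKL, Theorem A]).

1.3. *Ingredients of the proofs.* Suppose that a quadratic differential $q$ is holomorphic on an annulus around a little Julia set. We prove that its mass on a slightly smaller annulus is at most $C\|q-f_*q\|_{L^1}$, with $C$ independent of the period. The reason is that most of the annulus is covered by small univalent copies of the renormalization domain. On such a copy $q$ is almost constant, whereas no univalent line field is invariant under a quadratic-like map.

By duality, this estimate solves a cohomological equation for Beltrami differentials with uniform bounds. An implicit function argument then realizes a transverse perturbation of $R^nf$ of definite size by a tiny perturbation of $f$. This gives both expansion and rigidity.

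For contraction we choose a weak limit of invariant Beltrami differentials with the largest possible norm. It turns out to be a holomorphic line field, and such a field does not change the conformal class of the germ.

1.4. *Structure of the paper.* Section 2 contains the geometric preparations. Section 3 proves contraction. Section 4 proves the estimate for quadratic differentials, and Section 5 uses it to construct transverse disks. The three theorems are deduced in Section 6.

1.5. *Scope.* A set of germs with connected Julia sets is precompact exactly when the moduli are bounded below. So for an admissible family the Hyperbolicity Theorem covers every precompact invariant set. Bounds do fail for some combinatorics: by Lemma 2.2 they exclude maximal satellite copies of large period. We prove no new a priori bounds. Hyperbolicity is meant in the sense of [L1, §8.3], and we do not study global unstable leaves.

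1.6. *Historical notes.* Contraction for bounded combinatorics is due to Sullivan [S] and McMullen [McM2]. Avila and Lyubich [AL, Theorem 5.1] proved it for arbitrary combinatorics, assuming beau bounds over entire hybrid classes. As far as we know, bounds along one orbit had not been shown to suffice, in either the stable or the unstable direction, without restrictions on the combinatorics.

Rigidity was derived from bounds in [L2] under the secondary limbs condition, and in [KKL] under a weaker condition on puzzles. The very recent preprint [X] announces local connectivity of $\mathcal M$ at all parameters. That would contain the conclusion of our Rigidity Theorem, for which we therefore claim only an independent proof. We make no use of [X].

Small copies, univalent line fields, and expansion of the hyperbolic metric at each level are McMullen's ideas [McM1], [McM2]. The push-forward of quadratic differentials goes back to Thurston, and was applied to transversality in [T] and [LSS]. Lemma 2.7 is the infinitesimal pullback argument of [ALM]. Another approach to hyperbolicity for bounded combinatorics is due to Smania [Sm].

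1.7. *Notation.* Germs are normalized as $c+z^2+\dots$. For a quadratic-like map $g:U\to V$ we put $V^k=g^{-k}V$, and we write $\alpha(g),\beta(g)$ for its fixed points. For a vector field $a$ let
$$\Delta_ga=a\circ g-g'a .$$
A continuous vector field is *qc* if its distributional $\bar\partial$-derivative is bounded. A dot denotes the $t$-derivative at $t=0$. Positive constants $C,c$ and $\lambda>1$ depend only on $\mu$ unless stated otherwise, and may change from line to line.

# 2. Geometry of bounded orbits

2.1. *Background.* A family of quadratic-like maps with connected Julia sets has *bounded geometry* if $\operatorname{mod}(V\setminus\bar U)$ is bounded below, $\operatorname{diam}V/\operatorname{diam}K$ is bounded above, and the curves $\partial V$ are smooth quasicircles of bounded dilatation. Such a family is precompact up to rescaling. For each $k$, the distance from $V^{k+1}$ to $\partial V^k$ is comparable to $\operatorname{diam}K$. Since Julia sets are lower semicontinuous, compactness also gives:

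(2.1) for each $r>0$ there is $k$ such that $V^k$ lies in the filling of the $(r\operatorname{diam}K)$-neighborhood of $K$.

We use the following results of [L1].

**Q1** (Lemmas 3.6 and 4.1, Theorem 4.13). The set $\mathcal C(\mu)$ is compact, $\chi$ is continuous, and the germs of $\mathcal C(\mu)$ have representatives with bounded geometry. Hybrid equivalent germs of $\mathcal C(\mu)$ have such representatives that are hybrid conjugate with bounded dilatation.

**Q2** (§§4.4, 4.5, 4.8). Tangent vectors at $f$ are holomorphic functions near $K(f)$, modulo $\Delta_fa$ with $a$ affine. A vector is *horizontal* if it equals $\Delta_fa$, where $a$ is qc and $\bar\partial a=0$ a.e. on $K(f)$. It is *vertical* if it equals $\Delta_fa$, where $a$ is holomorphic on $\mathbb C\setminus K(f)$ and grows at most linearly. Vertical vectors form a line complementary to $E^h(f)$, and they extend to the domain of any representative. The splitting depends continuously on $f$.

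**Q3** (Theorems 4.11 and 4.18 with the Hurwitz Theorem; also [DH]). A holomorphic disk $G_t$ through a germ $G_0$ with connected Julia set either lies in the hybrid class of $G_0$ or meets it in a discrete set. In the second case, if $\chi(G_0)\in\partial\mathcal M$, there are arbitrarily small $t$ for which $J(G_t)$ is disconnected.

**Q4** (§§5.2–5.4). Each $R_M$ extends analytically near each point of its strip. Its differential preserves horizontal vectors and is transversally nonsingular.

Fix representatives $f:\mathbf U\to\mathbf V$ with bounded geometry for all $f\in\mathcal C(\mu)$, and call them *outer*. The *inner* representative $U\to V$ is the restriction with $V=\mathbf V^d$. Put $D(f)=V^{d'}$. The integers $d$ and $d'$ depend only on $\mu$; they are fixed in §2.3 and §5.3.

The norm $\|v\|$ is the sup-norm on $D(f)$, modulo $\Delta_f(\text{affine})$, and $|v|_\perp$ is the norm of the vertical component of $v$. By Q1 and Q2, $|v|_\perp\le C\|v\|$. Finally, $\operatorname{dist}$ is the sup-distance on a small fixed disk about $0$. It is a Montel metric on compact sets of germs [L1, §11.3].

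2.2. *Little Julia sets.* Let $f$ be $\mu$-bounded, with $f_n=R^nf$ and $f_{n+1}=R_{M_n}f_n$. In the dynamical plane of $f$, the germ $f_n$ appears as the germ $g_n$ of an iterate $f^{p_n}$ near a little Julia set $K_n\ni0$. Put
$$K_{n,j}=f^j(K_n),\qquad X_n=\bigcup_jK_{n,j}.$$
We recall the standard combinatorial facts [McM1, Ch. 7].

- Two distinct sets $K_{n,j}$ can meet only at their common $\beta$-point. They are disjoint if $M_{n-1}$ is primitive.
- The set $X_{n+1}$ contains no $\beta$-point of level $n$. In particular, $f^s(0)\in K_n$ only if $p_n\mid s$.
- If $M_n$ is a maximal satellite copy, all little Julia sets of level $n+1$ in $K_n$ contain $\alpha(g_n)$.

LEMMA 2.1. *Let $f:U'\to V'$ and $G:W'\to W$ be representatives of $f$ and $g_n$, with $W\subset U'$. Then $f^j(W')\subset U'$ for $j<p_n$, and $G=f^{p_n}$ on $W'$.*

*Proof.* Consider the open subset of $W'$ on which $f^{p_n}$ is defined, and let $O$ be its component containing $K_n$. On $O$ we have $f^{p_n}=G$. If $z_i\in O$ converge to $z\in W'$, the points $G(z_i)$ stay in a compact part of $V'$. Since $f$ is proper, the intermediate iterates of $z_i$ stay in a compact part of $U'$. Hence $z\in O$, and $O=W'$. □

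By (2.1), for large $d$ the inner representatives $g_n:U_n\to V_n$ satisfy $V_n\subset\mathbf U$ for all $n$. So they are restricted iterates of $f$. For $0<j<p_n$, the univalent map $f^{p_n-j}:f^j(U_n)\to V_n$ transports $g_n$ to a quadratic-like map
$$f^{p_n}:U_{n,j}\to V_{n,j}$$
with filled Julia set $K_{n,j}$. By the Koebe Theorem these maps also have bounded geometry, after $d$ is increased by one.

2.3. *Unbranched levels.* We call level $n$ *unbranched* if $V_n\cap X_{n+1}\subset K_n$. On such a level

(2.2) $\qquad f^s(0)\in V_n$ only if $p_n\mid s$.

Level $0$ is always unbranched.

LEMMA 2.2. *The satellite copies among the $M_n$ have bounded periods. For large $d$, level $n$ is unbranched unless $M_{n-1}$ is satellite and $M_n$ is primitive. In particular, one of any two consecutive levels is unbranched.*

*Proof.* First note that if $K_{n,j}$ meets $V_n^2$, then $\operatorname{diam}K_{n,j}\asymp\operatorname{diam}K_n$. Otherwise the smaller of the two sets would lie in the domain of the quadratic-like map belonging to the larger one. Being invariant under $f^{p_n}$, it would then be contained in the larger set.

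Suppose that $M_n$ is satellite, and rescale so that $\operatorname{diam}K_n=1$. The little Julia sets of level $n+1$ in $K_n$ all contain $\alpha(g_n)$, so their diameters are comparable. They are bounded below, because the central set contains both $0$ and the repelling point $\alpha(g_n)$. Each set contains a critical point of $f^{p_{n+1}}$ that lies outside the quadratic-like domains of the other sets. These critical points are therefore a definite distance apart, which bounds their number. The fixed point $\beta(g_n)$ lies in none of the sets, hence in none of the domains. Thus

(2.3) $\qquad\operatorname{dist}(\beta(g_n),X_{n+1}\cap K_n)\ge c$ if $M_n$ is satellite.

Now let $n$ be arbitrary, with $\operatorname{diam}K_n=1$, and put $F=f^{p_n}$. Suppose that $y\in V_n^e\cap X_{n+1}$ belongs to $K_{n,j}\ne K_n$, with $e$ large. The points $y_i=F^i(y)$, $i\le e-2$, lie in $V_n^2\cap K_{n,j}$. So each is the center of a disk of definite size in $U_n\cap U_{n,j}$. Two of them, $y_a$ and $y_b$ with $a<b$, are $\varepsilon$-close, where $\varepsilon\to0$ as $e\to\infty$.

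Let $W$ be the component of $V_n\cap V_{n,j}$ containing these two points. Let $W'$ be the component of $V_n^{b-a}\cap V_{n,j}^{b-a}$ containing $y_a$. These are topological disks, $W'\subset W$ lies at a definite distance from $\partial W$, and $F^{b-a}:W'\to W$ is proper. The non-escaping set of this map is nonempty and is contained in $K_n\cap K_{n,j}$. Hence $M_{n-1}$ is satellite, this set is the common $\beta$-point, and the map has degree one.

Its inverse contracts the hyperbolic metric of $W$ by a definite factor, and moves $y_b$ by $O(\varepsilon)$. Therefore $y_b$ is $O(\varepsilon)$-close to the $\beta$-point. Applying $f^{p_n-j}$, we find a point of $X_{n+1}\cap K_n$ that is $O(\varepsilon)$-close to $\beta(g_n)$. By (2.3), $M_n$ is primitive if $e$ is large enough. It remains to replace $d$ by $d+e$. □

By McMullen's theorem [McM1, Ch. 10], an infinitely renormalizable quadratic polynomial with infinitely many unbranched renormalizations of definite modulus has no invariant line field on its Julia set. Hence:

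COROLLARY 2.3. *A $\mu$-bounded germ $f$ has no invariant line field on $K(f)=J(f)$, and $\chi(f)\in\partial\mathcal M$.*

2.4. *Scales and expansion.*

LEMMA 2.4. *We have $\operatorname{diam}K_n\le C\lambda^{-n}\operatorname{diam}K_0$.*

*Proof.* If level $j$ is unbranched and $i<j$, then (2.2) gives $|f^{p_i}(0)-f^{p_j}(0)|\ge c\operatorname{diam}K_j$. So $K_0$ contains about $n/2$ points that are $(c\operatorname{diam}K_n)$-separated. Thus $\operatorname{diam}K_n\le Cn^{-1/2}\operatorname{diam}K_0$. Iterating this estimate gives the assertion. □

LEMMA 2.5. *If $n$ is large, $z\in V_n^2$, and $f^t(z)\in V_0^1\setminus V_0^5$, then*
$$|Df^t(z)|\ge c\lambda^n\operatorname{diam}K_0/\operatorname{diam}K_n .$$

*Proof.* By Lemmas 2.2 and 2.4, we can choose unbranched levels $n>j_1>\dots>j_s$, with $s\ge cn$ and $j_{i+1}\le j_i-2$, such that
$$V_n\subset V^3_{j_1},\qquad V_{j_i}\subset V^3_{j_{i+1}},\qquad V_{j_s}\subset V_0^5 .$$
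Before time $t$, the orbit of $z$ passes successively through the annuli $A_i=V^2_{j_i}\setminus V^3_{j_i}$. Let $\rho_i$ be the hyperbolic metric on the components of $\Omega_i=\mathbf V\setminus X_{j_i+1}$. Since $X_{j_i+1}$ is forward invariant and contains the critical value, $f$ does not contract $\rho_i$.

As $\Omega_i\supset V_{j_i}\setminus K_{j_i}$, the annulus $A_i$ has bounded $\rho_i$-diameter. The continuum $K_{j_i-1}$ contains $K_{j_i}$, and by (2.2) it is not contained in $V_{j_i}$. So it meets $A_i$. It is also disjoint from $\Omega_{i+1}\subset\Omega_i$. By the Schwarz Lemma, $\rho_{i+1}\ge\lambda\rho_i$ on $A_i$. Altogether,
$$|Df^t(z)|\,\rho_s(f^tz)\ge\lambda^{s-1}\rho_1(z).$$
Finally, $\rho_s(f^tz)\le C/\operatorname{diam}K_0$. Also $\rho_1(z)\ge c/\operatorname{diam}K_n$, because $\Omega_1$ omits the continuum $K_n$. □

2.5. *Horizontal vectors.* If $v=\Delta_fa$ along the orbits of a neighborhood of $K_n$, then the chain rule gives

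(2.4) $\qquad DR^nv=\Delta_{f_n}a_n$,

where $a_n$ is the vector field $a$ written in the normalized coordinate of level $n$.

LEMMA 2.6. *Let $v\in E^h(f)$ satisfy $|v|\le1$ on $V^k$. Then $v=\Delta_fa$ on $V^{k+2}$, where $|\bar\partial a|\le C_k$ on $\mathbb C$ and $\bar\partial a=0$ on $K(f)$. Moreover $\|DR^nv\|\le C_k$ for $n\ge n_0(k)$.*

*Proof.* We follow [L1, Lemma 4.7]. Take a restriction $U'\to V'$ with bounded geometry such that $V^{k+1}\Subset V'\Subset V^k$. Choose $a_0$ outside $U'$, with bounded $\bar\partial$-derivative, equal to $-v/f'$ near $\partial U'$ and to $0$ near $\partial V'$ and beyond. Extend it to $U'\setminus K(f)$ by the equation $v=\Delta_fa_0$. Then $\bar\partial a_0$ is invariant, hence bounded.

Extend $\bar\partial a_0$ by zero to $K(f)$ and solve $\bar\partial a=\bar\partial a_0$. The vector $v-\Delta_fa$ is both vertical and horizontal. So it vanishes after an affine correction of $a$. The last assertion follows from Lemmas 2.1 and 2.4, formula (2.4), and compactness of qc vector fields modulo affine ones. □

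LEMMA 2.7. *Let $g$ be $\mu$-bounded and let $v$ be holomorphic near $K(g)$. If $v=\Delta_ga$ at the points $g^k(0)$, $k\ge0$, for some qc vector field $a$, then $v$ is horizontal.*

*Proof.* Take a restriction $U'\to V'$ with $v$ holomorphic near $\bar U'$. Modify $a$ away from $K(g)$ so that the equation also holds on $\partial U'$. Put $a_0=a$, and define
$$a_{k+1}=(a_k\circ g-v)/g'\ \text{ on }U',\qquad a_{k+1}=a\ \text{ elsewhere}.$$
Inductively, $a_k=a$ on the orbit of $g(0)$. Hence $a_{k+1}$ has no pole at $0$, and $|\bar\partial a_{k+1}|\le\|\bar\partial a\|_\infty$. A limit $b$ of the Cesàro averages of the $a_k$ satisfies $v=\Delta_gb$ on $U'$. The differential $\bar\partial b$ is invariant, so it vanishes on $K(g)$ by Corollary 2.3. □

# 3. Contraction along hybrid classes

3.1. *Holomorphic line fields.* A Beltrami differential is called *regular* if it is locally of the form $\theta e^{-2iu}$, with $\theta>0$ constant and $u$ real harmonic. This property is conformally invariant.

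LEMMA 3.1. *Let $g$ be quadratic-like with connected filled Julia set $K$. Let $w=\Delta_ga$ be horizontal, with $a$ qc. If $\bar\partial a$ is regular on $W\setminus K$ for some neighborhood $W$ of $K$, then $w=\Delta_gb$ with $b$ holomorphic near $K$.*

*Proof.* Pass to the external model, and lift it to a strip $0<\operatorname{Im}z<h$. The map $g$ becomes a map $G$ that is analytic across $\mathbb R$, expanding on $\mathbb R$, and satisfies $G(z+1)=G(z)+2$. The differential becomes $\theta e^{-2iu}$, with $u$ harmonic on the strip. Periodicity and invariance give integers $m,k$ with
$$u(z+1)=u(z)+\pi m,\qquad u\circ G+\arg G'=u+\pi k,$$
where $\arg G'=0$ on $\mathbb R$. Replacing $z$ by $z+1$ in the second equation gives $m=0$.

Let $n(z)$ be the time at which $z$ leaves a thin strip. Since $\arg G'(z)=O(\operatorname{Im}z)$, and imaginary parts grow geometrically along orbits,
$$u(z)=-\pi k\,n(z)+O(1).$$
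The mean of $u$ over a horizontal period is an affine function of the height. Hence $k=0$, and $u$ is bounded near $\mathbb R$.

The boundary values of $u$ are $G$-invariant, so they equal a constant $u_0$ by ergodicity. By reflection, $u-u_0=\operatorname{Im}\psi$, where $\psi$ is holomorphic across $\mathbb R$ and real on $\mathbb R$. Define $\phi$ by $\phi'=e^\psi$ and $\phi(0)=0$. Both $\phi\circ G$ and $\phi(z+1)$ are real affine functions of $\phi$. Therefore the vector field
$$\gamma=\theta e^{-2iu_0}(\bar\phi-\phi)/\phi'$$
is periodic and $G$-invariant. It has bounded hyperbolic length, and $\bar\partial\gamma=\theta e^{-2iu}$. In the dynamical plane, then, $\Delta_g\gamma=0$, $\bar\partial\gamma=\bar\partial a$, and $\gamma\to0$ at $K$.

Write $w=\Delta_g\tilde a$ with $\bar\partial\tilde a=0$ on $K$. The invariant field $a-\tilde a$ vanishes at the repelling cycles, hence on $\partial K$. Put $b=a-\gamma$ outside $K$ and $b=\tilde a$ on $K$. By the gluing lemma [L1, Lemma 10.4], $b$ is holomorphic. Clearly $w=\Delta_gb$. □

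3.2. *Contraction.*

THEOREM 3.2. *If $f$ is $\mu$-bounded and $v\in E^h(f)$, then $\|DR^nv\|\le C\lambda^{-n}\|v\|$ for $n\ge n_0$.*

*Proof.* It suffices to show that $\|DR^Nv\|\le\frac12\|v\|$ for all large $N$, uniformly in $f$. Suppose not. Then there are $\mu$-bounded germs $f^i$, horizontal unit vectors $v^i$, and $N_i\to\infty$ with $\|DR^{N_i}v^i\|>1/2$.

By Lemma 2.6, $v^i=\Delta_{f^i}a^i$, where $\sigma^i=\bar\partial a^i$ is uniformly bounded, invariant near $K(f^i)$, and zero on $K(f^i)$. Consider sequences of pairs $(i,m)$ with $i$, $m$ and $N_i-m$ tending to infinity. Let $\mathcal W$ be the set of all limits $(g,a)$ of the pairs $(f^i_m,a^i_m)$ along such sequences, the vector fields being normalized to vanish at $0$ and $1$. For such a limit, $\sigma=\bar\partial a$ is the weak limit of the rescaled $\sigma^i$, and $w=\Delta_ga$ is horizontal.

*Step 1. For no $(g,a)\in\mathcal W$ do we have $w=\Delta_gb$ with $b$ holomorphic near $K(g)$.*

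Otherwise the horizontal vectors $DR^mv^i-\Delta_{f^i_m}b$ tend to zero on some fixed $V^k$. By Lemma 2.6, so do their images under $DR^{N_i-m}$. By (2.4) and Lemma 2.4, the images of $\Delta_{f^i_m}b$ also tend to zero, since $b$ is asymptotically affine on small scales. This contradicts the choice of $v^i$.

*Step 2. An extremal limit.*

Let $\theta$ be the supremum of $\|\sigma\|_{L^\infty(V^2)}$ over $\mathcal W$. By Step 1, $\theta>0$. For each $k$, take an element of $\mathcal W$ and a round disk $B_k\Subset V^2$ on which the average of $\sigma$ has modulus greater than $\theta-1/k$. Choose $L_k\ge k$ with $\lambda^{-L_k}\le\operatorname{diam}B_k/k$, where $\lambda$ comes from Lemma 2.5.

Going far enough along the sequence defining this element, we find $i_k\ge k$ and a level $n_k\ge L_k+k$, with $N_{i_k}-n_k\ge k$, such that the same inequality holds for $\sigma^{i_k}$ on level $n_k$. Put $m_k=n_k-L_k$. Along a subsequence, the pairs $(i_k,m_k)$ define a limit $(g,a)\in\mathcal W$. In particular $|\sigma|\le\theta$ on $V^2$.

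*Step 3. This $\sigma$ is regular on $V^3\setminus K(g)$.*

By invariance it is enough to consider a point $y\in\bar V^3\setminus\bar V^4$. Choose a smooth disk $V^3\Subset V'\Subset V^2$ with $g(y)\notin\bar V'$. Cut the annulus $V'\setminus g^{-1}\bar V'$ along a smooth arc avoiding $y$, obtaining a simply connected domain $D$.

Let $g_{(k)}\to g$ and $\sigma_k\to\sigma$ be the map and the differential on level $m_k$. Define $D_k$ for $g_{(k)}$ using the same disk $V'$ and a continuation of the same arc. View $B_k$ in the plane of $g_{(k)}$.

Up to a null set, $B_k\setminus K(g_{(k)})$ is covered by the disjoint tiles $\psi(D_k)$, where $\psi$ runs over the inverse branches of the iterates of $g_{(k)}$. These branches have uniformly bounded distortion on $D_k$. By Lemma 2.5, the tiles meeting $B_k$ have diameter $O(\operatorname{diam}B_k/k)$. Moreover $\sigma_k=0$ on $K(g_{(k)})$, and by invariance
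$$\int_{\psi(D_k)}\sigma_k=\int_{D_k}\sigma_k\,\psi'^2,\qquad\operatorname{area}\psi(D_k)=\int_{D_k}|\psi'|^2 .$$
Therefore some branch $\psi_k$ satisfies
$$\Big|\int_{D_k}\sigma_k\,\psi_k'^2\Big|\ge(\theta-o(1))\int_{D_k}|\psi_k'|^2 .$$

Normalize the $\psi_k$ and pass to a univalent limit $\psi$. We obtain $|\int_D\sigma\psi'^2|\ge\theta\int_D|\psi'|^2$. Since $|\sigma|\le\theta$, the differential $\sigma$ is a constant multiple of $\overline{\psi'}/\psi'$ on $D$, of modulus $\theta$. So it is regular near $y$.

Step 3 and Lemma 3.1 contradict Step 1. □

# 4. Almost invariant quadratic differentials

In this section and in §§5.1–5.2 we fix an unbranched level $g=f^p:U\to V$, and use the coordinate in which $g$ is normalized. If $f$ is a polynomial, we allow $\mathbf U=\mathbf V=\mathbb C$. For $q\in L^1(\mathbf V)$ and $\nu\in L^\infty(\mathbf V)$ let
$$f_*q(w)=\sum_{f(z)=w}\frac{q(z)}{f'(z)^2},\qquad f^*\nu=(\nu\circ f)\,\overline{f'}/f',$$
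with $f^*\nu=0$ outside $\mathbf U$. These operators are adjoint to each other and have norm at most one. Put
$$S=V^2\setminus V^5 .$$

4.1. *Inducing.* Let $T$ be the first return map to $S$. Its push-forward and pull-back are defined in the same way, and $(T^j)^*\sigma=0$ where $T^j$ is undefined.

LEMMA 4.1. *Let $\delta=\|q-f_*q\|_{L^1}$. Let $\sigma=\bar q/|q|$, with $\sigma=0$ where $q=0$. Then*
$$\int_S\big(|q|-\operatorname{Re}\,[q\cdot(T^j)^*\sigma]\big)\le j\delta .$$

*Proof.* Put $e=q-f_*q$, $q_S=1_Sq$, and $Lu=f_*(1_{\mathbf V\setminus S}\,u)$. Iterating the identity $q=e+f_*q_S+Lq$, we get
$$q_S=\sum_{i<n}1_SL^ie+\sum_{i<n}1_SL^if_*q_S+1_SL^nq .$$
The operator $1_SL^i$ pushes forward the part of a differential lying on the set of points that first visit $S$ at time $i$. These sets are disjoint. Hence the first sum has norm at most $\delta$, the second sum tends to $T_*q_S$, and the last term tends to zero.

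Thus $\|q_S-T_*q_S\|\le\delta$, and so $\|q_S-T^j_*q_S\|\le j\delta$. Pairing with $\sigma$ gives the assertion. □

4.2. *Copies.* A *copy of order $k\ge1$* is a univalent branch $\phi$ of $f^{-k}$ on $V$. Its *size* is $s(\phi)=|\phi'(0)|$. By the Koebe Theorem, $\operatorname{diam}\phi(V^1)\asymp s(\phi)$, and $\phi(V^i)$ contains the $cs(\phi)$-neighborhood of $\phi(V^{i+1})$ for $i=0,1$.

The point $\phi(0)$ is critical for $f^{k+1}$. Hence:

(4.1) if $\psi\ne\phi$ and the order of $\psi$ does not exceed that of $\phi$, then $\psi(0)\notin\phi(V)$.

Since $0\notin\phi(V)$, the copies for which $\phi(V^1)$ meets $V^2$ have bounded size. By (4.1), the centers $\phi(0)$ of those of size at least $r$ are $cr$-separated. So

(4.2) at most $Cr^{-2}$ of these copies have size at least $r$.

LEMMA 4.2. *Let $y\in V^2$. The number of visits of $y$ to $S$ up to time $k$ is at most $3(1+l)$, where $l$ is the number of copies $\phi$ of order at most $k$ with $y\in\phi(V^2)$.*

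*Proof.* Suppose $f^i(y)\in V^2$ with $i\ge1$, and pull $V$ back along the orbit. If the pullback is univalent, it is a copy with $y\in\phi(V^2)$.

Otherwise, for some $s\ge1$, the pullback at time $i-s$ contains $0$. By (2.2), $p\mid s$. So the pullback at time $i-p$ meets $K(g)$ and equals $U$. Then $f^{i-p}(y)\in V^3$, and $f^i(y)$ is its image under $g$.

Thus every visit belongs to a $g$-orbit that starts at time $0$ or at the order of one of the $l$ copies. A $g$-orbit meets $S$ at most three times. □

LEMMA 4.3. *For small $r>0$ there is $N\le Cr^{-2}$ such that each $z\in S$ satisfies one of the following.*

(a) *$T^N$ is not defined at $z$.*

(b) *There is a copy $\phi$, of some order $k$, with $s(\phi)<r$ and $z\in\phi(V^1)$, such that every point of $\phi(V^2)$ visits $S$ at most $N$ times up to time $k$, and every point of $\phi(V^3)$ visits $S$ at most $N$ times up to time $k+p$.*

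*Proof.* If no copy of size less than $r$ has $z\in\phi(V^1)$, then (a) follows from (4.2) and Lemma 4.2. Otherwise let $\phi$ be such a copy of least order $k$, and let $y\in\phi(V^2)$. We may assume $r$ so small that $y\in V^1$ lies within a definite distance inside $V^1$; the proofs of (4.2) and Lemma 4.2 apply to such $y$ as well.

We count the copies $\psi\neq\phi$ of order at most $k$ with $y\in\psi(V^2)$. By (4.2), at most $Cr^{-2}$ of them have size at least $r$. For any other, minimality of $k$ gives $z\notin\psi(V^1)$, so $s(\psi)\le C|y-z|\le Cs(\phi)$. On the other hand, $\psi(0)\notin\phi(V)$ gives $s(\psi)\ge cs(\phi)$. By (4.1), the centers of these copies are $cs(\phi)$-separated and lie within $Cs(\phi)$ of $y$. So their number is bounded. Lemma 4.2 now bounds the number of visits up to time $k$.

It remains to count the visits of a point $x\in V^3$ up to time $p$. Let $\psi$ be a copy of order at most $p$ with $x\in\psi(V^2)$. Its order is less than $p$, because $g$ is not univalent on $U$. Then $\psi(0)$ is a nonzero critical point of $f^p$, so it lies outside $U$. Hence $s(\psi)\ge c$, and we apply (4.2) and Lemma 4.2 once more. □

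4.3. *The main estimate.* Write $E_\eta$ for the open $\eta$-neighborhood of a set $E$.

THEOREM 4.4. *Suppose $E_\eta\subset S$, and let $\varepsilon>0$ be small. For every $q\in L^1(\mathbf V)$ and every integrable holomorphic function $Q$ on $E_\eta$,*
$$\int_E|q|\le C\varepsilon\int_{E_\eta}|q|+C\int_{E_\eta}|q-Q|+C(\varepsilon\eta)^{-4}\|q-f_*q\|_{L^1}.$$

*Proof.* Apply Lemma 4.3 with $r=\varepsilon\eta$. With $\sigma$ as in Lemma 4.1, define on $E_\eta$
$$\Theta=2|q-Q|+\sum_{j=1}^N\big(|q|-\operatorname{Re}\,[q\cdot(T^j)^*\sigma]\big),$$
and extend $\Theta$ by zero. All the terms are nonnegative, and

(4.3) $\qquad\displaystyle\int\Theta\le2\int_{E_\eta}|q-Q|+N^2\|q-f_*q\|_{L^1}$.

For $z\in E$ let $Q^*(z)$ be the supremum of $|Q|$ on the disk of radius $\eta/2$ about $z$. The mean value inequality gives $\int_EQ^*\le C\int_{E_\eta}|Q|$. Let $\operatorname{Max}$ denote the Hardy–Littlewood maximal operator. We claim that for almost every $z\in E$,

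(4.4) $\qquad|Q(z)|\le C\,[\operatorname{Max}(\Theta^{1/2})(z)]^2+C\varepsilon Q^*(z)$.

Since $\operatorname{Max}$ is bounded on $L^2$, the theorem follows by integrating (4.4) and using (4.3).

In case (a) of Lemma 4.3 we have $|Q(z)|\le\Theta(z)$, which gives (4.4). Consider case (b), and assume $Q(z)\ne0$. The set $\phi(V^1)$ lies within $C\varepsilon\eta$ of $z$. So it is contained in $E_\eta$, and $|Q-Q(z)|\le C\varepsilon Q^*(z)$ on it. Put
$$u=\overline{Q(z)\phi'^2}\,\big/\,|Q(z)\phi'^2|,\qquad Y(x)=2\Theta(\phi(x))+C\varepsilon Q^*(z).$$

For $x\in V^2\setminus V^4$, the point $x$ is one of the first $N$ returns of $\phi(x)$ to $S$. Use the corresponding term of $\Theta$, together with the inequality $|\sigma-u|^2\le2(1-\operatorname{Re}\sigma\bar u)$. This gives
$$|Q(z)|\,|\sigma(x)-u(x)|^2\le Y(x).$$
For $x\in A=V^3\setminus V^4$, the point $g(x)$ is also one of the first $N$ returns of $\phi(x)$. Therefore
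$$|Q(z)|\,|g^*\sigma(x)-u(x)|^2\le Y(x).$$
Combining this with the previous inequality at the point $g(x)$, we eliminate $\sigma$:

(4.5) $\qquad|Q(z)|^{1/2}\,|u(x)-g^*u(x)|\le Y(x)^{1/2}+Y(g(x))^{1/2},\qquad x\in A$.

Next, $\int_A|u-g^*u|\ge c$. Indeed, $g$ and the normalized map $\phi$ range over precompact families. If the integral vanished in a limit, the holomorphic function $(\phi\circ g)'/\phi'$ would have locally constant argument on an open set. It would then be constant on $U$. But it vanishes at $0$ and nowhere else.

Integrate (4.5) over $A$. We have $|g'|\asymp1$ on $A$, the map $\phi$ has bounded distortion, and $z\in\phi(V^1)$. So the integral of the right-hand side is at most $C\operatorname{Max}(\Theta^{1/2})(z)+C(\varepsilon Q^*(z))^{1/2}$. This proves (4.4). □

A Beltrami differential supported in an open set $\Omega$ is called *trivial in $\Omega$* if it annihilates all integrable holomorphic functions on $\Omega$.

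COROLLARY 4.5. *Every bounded Beltrami differential $\kappa$ supported in $E$ can be written as*
$$\kappa=\nu-f^*\nu+\tau+\kappa',$$
*where $\tau$ and $\kappa'$ are supported in $E_\eta$, $\tau$ is trivial in $E_\eta$, and*
$$\|\nu\|\le C(\varepsilon\eta)^{-4}\|\kappa\|,\qquad\|\tau\|\le C\|\kappa\|,\qquad\|\kappa'\|\le C\varepsilon\|\kappa\| .$$

*Proof.* Take the infimum over $Q$ in Theorem 4.4. The functional $q\mapsto\int\kappa q$ is then dominated by a sum of three seminorms. By the Hahn–Banach Theorem, it is a sum of three functionals, each dominated by one of them. These are represented by $\kappa'$, $\tau$ and $\nu-f^*\nu$ respectively. □

# 5. Transverse disks

5.1. *The linear problem.* Using level curves of the Riemann maps of $V^2$ and $V^4$, choose increasing smooth disks $\Omega_k$ and decreasing smooth disks $\Omega'_k$, $k\ge0$, with
$$V^5\Subset\Omega'_k\Subset V^4\subset V^3\Subset\Omega_k\Subset V^2 .$$
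We can do this so that each annulus $E_k=\Omega_k\setminus\bar\Omega'_k$ has its $c2^{-k}$-neighborhood inside $E_{k+1}$. Put $\vartheta=1/32$.

LEMMA 5.1. *Let $\kappa_k$ be supported in $E_k$, with $\|\kappa_k\|\le\vartheta^k$. Then there are $\nu$ with $\|\nu\|\le C$, and $\tau_k$ trivial in $E_k$ with $\tau_0=0$ and $\|\tau_k\|\le C\vartheta^k$, such that*
$$\nu-f^*\nu=\sum_k(\kappa_k-\tau_k).$$

*Proof.* Fix $\varepsilon$ in Corollary 4.5 so that $C\varepsilon\le\vartheta/2$. Start with $\kappa_0'=0$. Inductively, apply the corollary on $E_k$ to write
$$\kappa_k+\kappa'_k=\nu_k-f^*\nu_k+\tau_{k+1}+\kappa'_{k+1}.$$
Then $\|\kappa'_k\|\le\vartheta^k$, $\|\tau_{k+1}\|\le C\vartheta^k$, and $\|\nu_k\|\le C16^k\vartheta^k$. Sum over $k$. □

5.2. *The nonlinear problem.*

LEMMA 5.2. *Let $W$ be holomorphic on $V$, with $|W|\le1$. There is a holomorphic family $\nu_t$, $|t|<t_1(\mu)$, with $\|\nu_t\|\le C|t|$, and there are qc homeomorphisms $H_t,h_t$ of $\mathbb C$ with Beltrami coefficients $\nu_t$ and $f^*\nu_t$, such that:*

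- *$H_t$ and $h_t$ depend holomorphically on $t$, and $H_0=h_0=\mathrm{id}$;*
- *$H_t=h_t$ outside $V^2$;*
- *$\dot H-\dot h=W$ on $V^5$.*

*Proof.* Let $B_k$ be the Bers map of the disk $\Omega_k$. We use its standard properties [G]. It is a holomorphic map from the unit ball of $L^\infty(\Omega_k)$ to a Banach space, bounded by an absolute constant. Its fibers are the Teichmüller classes relative to $\partial\Omega_k$. Its derivative at $0$ has a right inverse of absolutely bounded norm, and its kernel consists of the differentials trivial in $\Omega_k$.

For $Q$ holomorphic on $\Omega_k$, the maximum principle gives $\int_{\Omega_k}|Q|\le C\int_{E_k}|Q|$. By the Hahn–Banach Theorem, every vector $y$ in the target of $B_k$ therefore equals $DB_k(0)\kappa$ for some $\kappa$ supported in $E_k$ with $\|\kappa\|\le C\|y\|$.

Let $\mathcal X$ be the Banach space of sequences $x=(\nu,\omega_0,\omega_1,\dots)$ such that $\nu\in L^\infty(\mathbf V)$, $\omega_k\in L^\infty(E_k)$, and
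$$\nu-f^*\nu=\sum_k\omega_k,\qquad\|x\|=\max\big(\|\nu\|,\ \sup_k\vartheta^{-k}\|\omega_k\|\big)<\infty .$$
Put $\nu^{(k)}=f^*\nu+\sum_{i<k}\omega_i$, and define
$$\Phi(x)=\Big(B_k\big(\nu^{(k+1)}|\Omega_k\big)-B_k\big(\nu^{(k)}|\Omega_k\big)\Big)_{k\ge0}.$$
Give the target space the norm $\sup_k\vartheta^{-k}\|y_k\|$. The maps $B_k$ are uniformly Lipschitz on the ball of radius $1/2$. Hence $\Phi$ is holomorphic and bounded on a ball of fixed radius in $\mathcal X$, and $\Phi(0)=0$. Its derivative is
$$D\Phi(0)x=(DB_k(0)\omega_k)_{k\ge0}.$$
By Lemma 5.1, taking $\omega_k=\kappa_k-\tau_k$, every $y$ has a preimage under $D\Phi(0)$ of norm at most $C\|y\|$.

Choose a cutoff function $\xi$ with bounded gradient, supported in $\Omega_0$ and equal to $1$ near $\bar\Omega_0'$. Apply Lemma 5.1 to $\kappa_0=\bar\partial(\xi W)$ and $\kappa_k=0$ for $k\ge1$. Since $\kappa_0$ is trivial in $\Omega_0$, we obtain a vector $x_1\in\ker D\Phi(0)$ of bounded norm.

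Now solve $\Phi(\sum_{j\ge1}x_jt^j)=0$ term by term. At each step choose for $x_j$ a preimage under $D\Phi(0)$ with the above norm bound. By the Cauchy estimates, $\sum\|x_j\|t^j$ is majorized by the analytic solution $A(t)$, $A(0)=0$, of an equation
$$A=Ct+\frac{CA^2}{1-CA}.$$
So the series converges on a disk whose radius depends only on $\mu$. Let $\nu_t$ be the first component of its sum.

For each $k$, the differentials $\nu^{(k)}$ and $\nu^{(k+1)}$ coincide outside $\Omega_k$ and are Teichmüller equivalent in $\Omega_k$. Their solutions on $\mathbb C$, normalized at two points outside $V$, therefore coincide outside $\Omega_k$. Letting $k\to\infty$ gives $H_t=h_t$ outside $V^2$.

Finally, $\dot H-\dot h$ has compact support, and its $\bar\partial$-derivative is $\bar\partial(\xi W)-\sum\tau_k$. The Cauchy transform of $\tau_k$ vanishes outside $\bar E_k$, by triviality. Hence $\dot H-\dot h=W$ on $V^5$. □

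5.3. *Perturbing a deep renormalization.*

PROPOSITION 5.3. *There is $t_0=t_0(\mu)>0$ with the following property. Let $f$ be $\mu$-bounded and let $n\ge1$. Then there is a holomorphic family $F_t$, $|t|<t_0$, with $F_0=f$, consisting of quadratic polynomials if $f$ is one, such that:*

(a) *The maps $F_t$ are uniformly bounded on $D(f)$. There is a holomorphic motion $h_t=\mathrm{id}+O(|t|)$ of $D(f)$ with*
$$F_t^s(0)=h_t(f^s(0)),\qquad0\le s<p_{n-1}.$$

(b) *The germ $f_n$ continues to a holomorphic family $G_t$ of normalized restrictions of $F_t^{p_n}$. This family is uniformly bounded on $D(f_n)$, and $|\dot G|_\perp\ge c$.*

*Proof.* Suppose first that level $n\ge0$ is unbranched. Write $g=f^p:U\to V$ for it, and put $c_s=f^s(0)$.

*Choice of $W$.* For any tangent vector $v$ at $g$, the vector field $v/g'$ has at most a simple pole at $0$. Split it into its invariant and anti-invariant parts under the deck involution of $g$. The anti-invariant part is holomorphic, so $v=W_1\circ g+g'a$ with $W_1$ and $a$ holomorphic near $K(g)$. Thus $v$ differs from $(W_1+a)\circ g$ by the horizontal vector $-\Delta_ga$.

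By Runge's Theorem, $W\circ g$ is therefore non-horizontal for some polynomial $W$. By Q1 and Q2, we can choose $W$ with $|W|\le1$ on $V$ and $|W\circ g|_\perp\ge c$.

*The family $F_t$.* Apply Lemma 5.2 to $W$. Since $g$ has no attracting fixed point, $|c_p|\asymp1$. Post-compose $H_t$ and $h_t$ with a common affine map so that $h_t$ fixes $0$ and $c_p$. The maps
$$F_t=H_t\circ f\circ h_t^{-1}$$
are holomorphic and depend holomorphically on $t$ (see [L1, §4.2]). They are quadratic-like, or quadratic polynomials in the case $\mathbf U=\mathbf V=\mathbb C$.

By (2.2), $H_t(c_s)=h_t(c_s)$ whenever $p\nmid s$. Hence $F_t^s(0)=h_t(c_s)$ for $s<p$, and the critical values of $F_t^p$ are $H_t(c_1),\dots,H_t(c_p)$. Since the Beltrami coefficients are $O(|t|)$, normalizing on the scale of $K(f)$ gives (a), with $p$ in place of $p_{n-1}$.

*The family $G_t$.* Return to the coordinate of level $n$. For $y\in V\setminus\{c_p\}$, the point $H_t(y)$ is never a critical value of $F_t^p$. So $H_t$ lifts to a holomorphic motion $L_t$ of $U$ with

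(5.1) $\qquad F_t^p\circ L_t=H_t\circ g,\qquad L_t(0)=0$.

At the points $c_{kp}$, the map $h_t$ satisfies the same equation. Hence $L_t=h_t$ on the critical orbit of $g$. In particular $L_t$ fixes $0$ and $c_p$. By the $\lambda$-lemma, $L_t=\mathrm{id}+O(|t|)$ on $U$. Thus $G_t=F_t^p$ is defined and bounded on $V^2$ for $|t|<t_0$.

Differentiating (5.1) gives $\dot G=\dot H\circ g-g'\dot L$. On the critical orbit of $g$ this becomes
$$\dot G-W\circ g=\Delta_g\dot h .$$
By Lemma 2.7, $\dot G-W\circ g$ is horizontal. Hence $|\dot G|_\perp\ge c$. Normalizing $G_t$ does not change this tangent vector.

*Branched levels.* If level $n$ is not unbranched, then by Lemma 2.2 level $n-1$ is unbranched and $M_{n-1}$ is one of finitely many satellite copies. Take the family constructed on level $n-1$ and apply $R_{M_{n-1}}$. The germs in $\mathcal C(\mu)$ whose renormalization of this type lies in $\mathcal C(\mu)$ form a compact set. So Q4 gives (b), after decreasing $t_0$ and $c$, provided that $d'$ is large enough. This fixes $d'$. □

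# 6. Hyperbolicity, rigidity and the horseshoe

6.1. *Proof of the Hyperbolicity Theorem.* The first inequality in (i) is Theorem 3.2.

*Expansion.* By Q4, the ratio $\Lambda_n(f)=|DR^nv|_\perp/|v|_\perp$ is independent of the non-horizontal vector $v$, and is multiplicative along orbits. Taking $v=\dot F$ from Proposition 5.3 gives
$$\Lambda_n(f)\ge c/|\dot F|_\perp\ge c .$$

We claim that $|\dot F|_\perp\to0$ as $n\to\infty$, uniformly in $f$. Take any sequence of these families with $n\to\infty$, and pass to a limit family $F_t$ and a limit motion $h_t$. By Corollary 2.3 and continuity of $\chi$, we have $\chi(F_0)\in\partial\mathcal M$. By (a),
$$F_t^s(0)=h_t(F_0^s(0))\quad\text{for all }s .$$
So $J(F_t)$ is connected for all small $t$. By Q3, the limit family lies in a hybrid class, and its velocity is horizontal. The claim follows from Q2.

Hence $\Lambda_N\ge2$ for some $N=N(\mu)$. Together with $\Lambda_n\ge c$, this gives $\Lambda_n\ge C^{-1}\lambda^n$.

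*Stable leaves.* By Q1, the germs $f$ and $\tilde f$ are joined by a Beltrami path of bounded dilatation between representatives with bounded geometry. The velocity of this path is horizontal and bounded on a definite neighborhood of the Julia set. The conjugacies transport suitable restricted representatives of all the renormalizations of $f$. So every germ on the path is $\mu'$-bounded, with $\mu'=\mu'(\mu)>0$. Integrating the estimate of Theorem 3.2 along the path gives (ii).

*Unstable lines.* Let $\mathbf f\in\mathcal A_\mu$, and let $u_n$ be a unit vertical vector at $f_{-n}$. Apply Proposition 5.3 to $f_{-n}$ and level $n$, and write $\dot F=xu_n+v$, with $v$ horizontal and bounded. For $n\ge n_0$, the vector
$$x\,DR^nu_n=\dot G-DR^nv$$
has norm at most $C$ and transverse norm at least $c$. Thus the line through $DR^nu_n$ is spanned by a vector $e_n\in u_0+E^h(f_0)$ with $\|e_n\|\le C$.

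For $m\ge n+n_0$, the same statement at $f_{-n}$ shows that $DR^{m-n}u_m$ is proportional to $u_n+v'$, with $v'$ horizontal and bounded. By (i), $\|e_m-e_n\|\le C\lambda^{-2n}$. Let $E^u(\mathbf f)$ be spanned by $\lim e_n$. These lines are invariant by construction and satisfy (iii). □

6.2. *Maximal copies.*

LEMMA 6.1. *The family of maximal copies is shrinking.*

*Proof.* Otherwise distinct maximal copies $M^i$ of diameter greater than $\varepsilon$ converge to a nontrivial continuum $L\subset\mathcal M$.

Let $M$ be a maximal copy. By the Decoration Theorem [Du], [PR], only finitely many components of $\mathcal M\setminus M$ have diameter greater than $\varepsilon$. The closure of each component meets $M$ in one point. So $L\cap M$ is finite. Similarly, the limbs of $\mathcal M$ shrink by the Yoccoz inequality [H], so $L$ meets the closed main hyperbolic component in a finite set.

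Since $L$ is uncountable, it contains a non-renormalizable parameter all of whose cycles are repelling. By Yoccoz's parapuzzle theorem [H], this parameter has a neighborhood of diameter less than $\varepsilon$ whose boundary meets $\mathcal M$ in a finite set. All but finitely many $M^i$ must meet this finite set. This is impossible, as they are disjoint. □

6.3. *Proof of the Rigidity Theorem.* Let $M^n\ni c$ be the copy of level $n$. The straightening of $R^n$ maps $M^{n+1}$ onto $M_n$. If the sequence $M_n$ takes finitely many values, then $c$ has bounded type, and the assertion is [DL, Theorem B]. Otherwise $\operatorname{diam}M_n\to0$ along a subsequence, to which we now restrict.

Proposition 5.3 provides polynomials $P_{c_n(t)}$ with $c_n(0)=c$, and families $G_{n,t}$ of restricted iterates. The holomorphic functions $c_n$ are nonconstant by (b). By (a), they are uniformly bounded and every limit function takes values in $\mathcal M$. Since $c\in\partial\mathcal M$, the Open Mapping Theorem shows that $c_n\to c$ locally uniformly.

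Pass to a limit $G_{n,t}\to G_t$. This family is transverse to the hybrid class of $G_0$. By Q3, there is a small circle $|t|=s$ on which it avoids that class. The copies $M_n$ converge to the point $\chi(G_0)$. Hence, for large $n$,

(6.1) no germ $G_{n,t}$ with $|t|=s$ is hybrid equivalent to a polynomial in $M_n$.

Let $Z$ be the set of $c'\in M^{n+1}$ for which there is $t$, $|t|\le s$, with
$$c'=c_n(t),\qquad R^nP_{c'}=G_{n,t}.$$
This set is closed and contains $c$. By (6.1), the corresponding $t$ always satisfies $|t|<s$. Since $c_n$ is an open map, and $R^n$ is locally given by analytic continuation (Q4), the set $Z$ is also open in $M^{n+1}$.

As $M^{n+1}$ is connected, it equals $Z$. So it is contained in $c_n(\{|t|\le s\})$, and the nest shrinks to $c$. It is standard that this implies local connectivity at $c$ (see [L1, §7.4]). □

6.4. *Proof of the Horseshoe Theorem.* Let $\mathbf f,\tilde{\mathbf f}\in\mathcal A_\mu$ have the same itinerary. The straightening of a $\mu$-bounded germ is $\mu'$-bounded for some $\mu'>0$. So by the Rigidity Theorem, $f_n$ and $\tilde f_n$ are hybrid equivalent for every $n$. By part (ii) of the Hyperbolicity Theorem,
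$$\operatorname{dist}(f_n,\tilde f_n)\le C\lambda^{-k}\quad\text{for every }k\ge0 .$$
Thus $\mathbf f=\tilde{\mathbf f}$.

Now suppose that $\mathcal L$ has a priori bounds $\mu$, and let $(M_n)\in\mathcal L^{\mathbb Z}$. For each $k$, take a $\mu$-bounded germ with combinatorics $(M_n)_{n\ge-k}$. By Q1, a diagonal subsequence of their orbits converges. The limit is an orbit in $\mathcal A_\mu$ with the prescribed itinerary, because the strips are closed and the condition imposed by the next symbol excludes the root of each copy.

This defines a bijection $\mathcal L^{\mathbb Z}\to\mathcal A_\mu$ conjugating the shift to $R$. If itineraries converge, then every limit of the corresponding orbits has the limit itinerary. By uniqueness and compactness, the bijection is continuous. □
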